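\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\GG}{\mathcal G}
\newcommand{\rr}{\mathsf r}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Extremal fluctuations of internal DLA]{Critical Gaussian chaos and the limit law for the extremal fluctuations of two-dimensional internal DLA}
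\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The internal DLA cluster of $N$ particles on $\Z^2$ is nearly a disc of radius $\sqrt{N/\pi}$. We prove that its outer and inner radii, after deterministic centering and with no scaling, converge jointly in law to a pair of randomly shifted Gumbel variables. More generally, the extreme arrival times in angular sectors are described in the limit by two Poisson processes with random intensities. These intensities are, up to deterministic weights, the critical multiplicative chaos measures of a log-correlated Gaussian field on the circle and of its negative. The proof rests on a Gibbs-Markov decomposition of the arrival times, which we derive by writing the cluster as the solution of an obstacle problem with independent coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Internal diffusion limited aggregation (internal DLA) is the increasing sequence of random sets $A_N\subset\Z^2$ in which $A_0=\emptyset$ and $A_{N+1}$ is obtained from $A_N$ by adding the first site outside $A_N$ visited by a new simple random walk from the origin. The model goes back to Meakin and Deutch~\cite{MD} and Diaconis and Fulton~\cite{DF}. With $r:=\sqrt{N/\pi}$, its \emph{outer} and \emph{inner errors} are
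\begin{equation}
\delta^+_N:=\max_{z\in A_N}|z|-r\qquad\text{and}\qquad\delta^-_N:=r-\min_{z\notin A_N}|z|.
\end{equation}
This paper determines the limit law of these two quantities.

Lawler, Bramson and Griffeath~\cite{LBG} proved that $\delta^\pm_N=o(r)$, and Lawler~\cite{Law} improved this to $r^{1/3}$ up to logarithms. The almost sure bound $O(\log r)$ is due to Jerison, Levine and Sheffield~\cite{JLS1} and Asselah and Gaudilli\`ere~\cite{AG1,AG2}. In the other direction, \cite{AG3} gives a lower bound of order $\sqrt{\log r\log\log r}$, attained infinitely often by at least one of the errors, and conjectures that $\log r$ is the true order. Simulations~\cite{FL} support this.

Averaged fluctuations are better understood. Jerison, Levine and Sheffield~\cite{JLS2} showed that, when particles are released at Poisson times, the deviation from the disc converges as a random distribution on the circle to
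\begin{equation}\label{E:JLS}
\frac1{\sqrt{2\pi}}\Bigl(\frac{g_0}{\sqrt2}+\sum_{j\ge1}\frac{g_j\cos j\theta+g_j'\sin j\theta}{\sqrt{j+1}}\Bigr),
\end{equation}
where $g_j,g_j'$ are independent standard normals. (See \cite{BSY} for recent results of this kind on cylinders.) The field \eqref{E:JLS} is log-correlated and has no pointwise values, whereas $\delta^\pm_N$ are decided by single lattice sites. This leaves two questions:
\begin{enumerate}
\item Do $\delta_N^+$ and $\delta_N^-$ converge in law after centering?
\item If so, how is the limit related to the field \eqref{E:JLS}, and what trace of the lattice does it keep?
\end{enumerate}
We answer the first question affirmatively. For the second, we identify the limit up to two deterministic functions of the direction.

The guiding idea comes from the work of Biskup and Louidor~\cite{BL} on the discrete Gaussian Free Field. There the Gibbs-Markov property splits the field into a smooth Gaussian \emph{binding field} and independent local pieces. The local pieces affect the extremes only through a deterministic density, and the binding field turns that density into a derivative martingale. This identifies the intensity of the extremal process with a critical chaos.

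Internal DLA has no evident decomposition of this kind, and our main task is to construct one. We first observe that the process in Poisson time is \emph{exactly} a divisible sandpile in which the sites have independent exponential capacities. Using the maximum principle, we then show that an arrival time near a given circle is the sum of a linear statistic of the capacities, a local term and an error that tends to zero. This fails only on events so rare that the extremal sites do not see them. The linear statistic serves as the binding field.

\section{Main results}

\subsection{Limit process}
Let $\T:=\R/2\pi\Z$ and, for $0\le\rr<1$, let
\[
h_\rr(\theta):=\sum_{j\ge1}\rr^{\,j+1}\,\frac{g_j\cos j\theta+g_j'\sin j\theta}{\sqrt{j+1}},\qquad\theta\in\T.
\]
The critical Gaussian multiplicative chaos measures of the limiting field and of its negative are
\begin{equation}\label{E:Z}
\mathsf Z^\pm(\dd\theta):=\lim_{\rr\uparrow1}\,\bigl(\sqrt2\Var h_\rr(\theta)\mp h_\rr(\theta)\bigr)\,e^{\pm\sqrt2h_\rr(\theta)-\Var h_\rr(\theta)}\,\dd\theta .
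\end{equation}
The limits exist jointly in law; see Lemma~\ref{L:chaos}. We set
\begin{equation}
\alpha:=2\sqrt\pi\qquad\text{and}\qquad\mm(R):=\frac1{\sqrt\pi}\Bigl(\log R-\frac34\log\log R\Bigr).
\end{equation}

Let $N(z):=\min\{N\colon z\in A_N\}$. Consider two radii with
\begin{equation}\label{E:radii}
R_-\to\infty,\qquad R_+-R_-\to\infty,\qquad R_+/R_-\to1.
\end{equation}
For an arc $I\subseteq\T$ of positive length, define
\[
N^+(I):=\min\{N(z)\colon|z|\ge R_+,\ \arg z\in I\},\qquad N^-(I):=\max\{N(z)\colon|z|<R_-,\ \arg z\in I\}.
\]
Thus $N^+(I)$ is the time when the cluster first crosses the outer circle in a direction from~$I$, and $N^-(I)$ is the time when it fills the corresponding sector of the inner disc. We normalize these by
\begin{equation}
M^\pm(I):=\pm\frac{\pi R_\pm^2-N^\pm(I)}{2\pi R_\pm}-\mm(R_\pm).
\end{equation}

\begin{theorem}[Limit process]\label{T:1}
There are deterministic Borel functions $c_\pm\colon\T\to[0,\infty)$, with $0<\int_Ic_\pm\,\dd\mathsf Z^\pm<\infty$ a.s.\ for each arc~$I$, such that the following holds. Given $(\mathsf Z^+,\mathsf Z^-)$, let $\Pi^+$ and $\Pi^-$ be independent Poisson point processes on $\T\times\R$ with intensities
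\[
c_\pm(\theta)\,\mathsf Z^\pm(\dd\theta)\otimes\alpha e^{-\alpha x}\dd x .
\]
Then in the limit \eqref{E:radii}, jointly for both signs and any finite family of arcs,
\[
M^\pm(I)\ \overset{\rm law}\longrightarrow\ \max\{x\colon(\theta,x)\in\Pi^\pm,\ \theta\in I\}.
\]
\end{theorem}

\subsection{Inner and outer errors}
Write $\mathcal Z^\pm:=\int_\T c_\pm\,\dd\mathsf Z^\pm\in(0,\infty)$.

\begin{theorem}[Limit law of the errors]\label{T:2}
For all $x_+,x_-\in\R$, and with $r=\sqrt{N/\pi}$,
\[
\PP\bigl(\delta_N^+\le\mm(r)+x_+,\ \delta_N^-\le\mm(r)+x_-\bigr)\underset{N\to\infty}\longrightarrow\EE\exp\bigl\{-e^{-\alpha x_+}\mathcal Z^+-e^{-\alpha x_-}\mathcal Z^-\bigr\}.
\]
In particular, the outer radius of $A_N$ minus its inner radius, centered by $2\mm(r)$, converges in law to $\alpha^{-1}(G_++G_-+\log(\mathcal Z^+\mathcal Z^-))$, where $G_+$ and $G_-$ are standard Gumbel variables independent of each other and of $(\mathcal Z^+,\mathcal Z^-)$.
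\end{theorem}

The locations of the extremes converge as well.

\begin{corollary}[First exit and last hole]\label{C:loc}
Let $\theta^+$ be the argument of the first site with $|z|\ge R_+$ to be occupied, and $\theta^-$ that of the last site with $|z|<R_-$ to be occupied. For each arc $I$ and $x\in\R$,
\[
\PP\bigl(\theta^\pm\in I,\ M^\pm(\T)\le x\bigr)\longrightarrow\EE\Bigl(\frac{\int_Ic_\pm\,\dd\mathsf Z^\pm}{\mathcal Z^\pm}\,\exp\{-e^{-\alpha x}\mathcal Z^\pm\}\Bigr).
\]
\end{corollary}

\subsection{Remarks}
(1) \emph{The weights}: The functions $c_\pm$ carry all the dependence on the lattice. They play the part of the tail density in \cite[Theorem~2.6]{BL}. We obtain them as limits of the expectations \eqref{E:c}, which involve a straight front with normal direction~$\theta$. We have no closed formula for them, and we do not know whether they are constant.

(2) \emph{Order of the errors}: Theorem~\ref{T:2} implies the conjecture from \cite{AG3} mentioned above. The bounds of \cite{LBG,Law,JLS1,AG1,AG2} are not used in the proof.

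(3) \emph{Borrowed ideas}: The passage from local tails to a derivative martingale follows \cite[Theorem~6.1]{BL}. The truncated moment estimates follow Bramson~\cite{Br}, A\"id\'ekon~\cite{Ai}, Bramson, Ding and Zeitouni~\cite{BDZ} and Madaule~\cite{Ma}. The divisible sandpile with unit capacities and its obstacle problem are due to Levine and Peres~\cite{LP}; Lemma~\ref{L:sand} combines these with the usual exponential clocks of a Markov chain. Testing the cluster against a Poisson kernel is an idea of~\cite{JLS1}, and Lemma~\ref{L:screen} is an analogue of their estimate on thin tentacles.

\subsection{Outline}
Section~\ref{S:3} introduces the sandpile and the binding field and collects Gaussian estimates. In Section~\ref{S:4} we state the Gibbs-Markov decomposition (Proposition~\ref{P:GM}) and deduce the main results from it. The decomposition is proved in Section~\ref{S:5}. The Appendix contains the estimates on the Green function of a lattice disc.

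\section{Preliminaries}\label{S:3}

We identify $\R^2$ with $\mathbb C$ and write $B(x,\ell):=\{z\in\Z^2\colon|z-x|<\ell\}$ and $B_R:=B(0,R)$. The outer vertex boundary is denoted by $\partial$, and $\Delta f(z):=\frac14\sum_{y\sim z}f(y)-f(z)$. For finite $B$, let $G_B$ be the Green function of the walk killed outside~$B$, let $G_Bf(z):=\sum_yG_B(z,y)f(y)$, and let $\omega_B$ be the exit distribution from $B$ of the walk started at~$0$. Thus $\Delta G_B(0,\cdot)=\omega_B-\delta_0$. The parameters $\lambda,\mu,\rho$ are always powers of two, and so is $\ell$ when it indexes scales.

\subsection{A sandpile with random capacities}
Let $(E_z)_{z\in\Z^2}$ be independent exponential variables with mean one, and put $\xi_z:=E_z-1$. We call $E_z$ the capacity of~$z$. Start with no mass anywhere. Let $A(t)$ be the set of sites whose mass has reached their capacity by time~$t$, and let each site $z$ receive mass at rate $\omega_{A(t)}(z)$. Denote by $F(z)$ the time at which $z$ joins this set, and define
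\[
u_t:=\int_0^tG_{A(s)}(0,\cdot)\,\dd s .
\]

\begin{lemma}\label{L:sand}
The successive values of $A(t)$ form an internal DLA process $(A_N)$, and $F(z)=t_{N(z)}$ for the points $t_1<t_2<\cdots$ of a rate-one Poisson process independent of $(A_N)$. Moreover, $\{u_t>0\}=\{F<t\}$ and
\begin{equation}\label{E:obst}
t\delta_0+\Delta u_t\le E,\quad\text{with equality on }\{u_t>0\}.
\end{equation}
For finite $B\subset\Z^2$ we have $u_t\ge G_B(t\delta_0-E)$. If $0\notin B$ and $\varphi\ge0$ obeys $\Delta\varphi\le E$ on $B$ and $\varphi\ge u_t$ on $\partial B$, then $\varphi\ge u_t$ on~$B$.
\end{lemma}

\begin{proof}
Condition on the history up to a jump to the set~$A$. By lack of memory, the remaining capacities of the sites outside $A$ are independent exponentials with mean one. The next jump therefore adds $z$ with probability $\omega_A(z)$, after an independent exponential time with mean one. Since $A(t)$ is connected and contains $0$ when non-empty, $\{u_t>0\}=\{F<t\}$. The mass at time $t$ is $\int_0^t\omega_{A(s)}\dd s=t\delta_0+\Delta u_t$, which gives \eqref{E:obst}. The last two claims follow from the maximum principle, because $u_t-G_B(t\delta_0-E)$ is superharmonic on~$B$ and $u_t-\varphi$ is subharmonic on $B\cap\{u_t>0\}$.
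\end{proof}

\subsection{The binding field}
Fix $R_\pm$ as in \eqref{E:radii}. Call a dyadic square of $\Z^2$ of side $2^j$ admissible if $j=0$, or if all its sites are at distance at least $100\cdot4^j$ from both circles $\{|y|=R_\pm\}$. The maximal admissible squares, called \emph{tiles}, partition~$\Z^2$. The tile containing a site at distance $x$ from the union of the circles has side comparable to $\sqrt{1+x}$.

Let $\WW$ be a white noise on $\R^2$, and let $\WW_y$ be its integral over the unit cell centered at $y\in\Z^2$. By the theorem of Koml\'os, Major and Tusn\'ady~\cite{KMT}, we can construct the capacities in a tile $\mathsf t$ from $(\WW_y)_{y\in\mathsf t}$ and an independent auxiliary variable so that
\begin{equation}\label{E:KMT}
\PP\Bigl(\Bigl|\sum_{y\in\mathsf t}(\xi_y-\WW_y)\Bigr|>C\log|\mathsf t|+x\Bigr)\le Ce^{-cx},\qquad x\ge0 .
\end{equation}
We do this independently in all tiles, by a rule that depends only on the size of the tile.

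From now on we fix a sign, unless stated otherwise, and write $R:=R_\pm$. We put
\[
n:=\log R,\qquad m:=\sqrt{2\pi}\,\mm(R)=\sqrt2\,n-\tfrac3{2\sqrt2}\log n,\qquad\kappa:=m/n .
\]
An event has \emph{depth} $\ell$ if it is determined by the auxiliary variables and by $\WW$ on $\{|y|\ge R-\ell\}$. The \emph{anchors} are the points $a=Re^{i\theta_a}$ with $\theta_a=2j/R$ for an integer $0\le j<\pi R$.

For $|a|=R$, let $P(y,a):=(R^2-|y|^2)_+/(2\pi R|y-a|^2)$ be the Poisson kernel. It obeys $P(y,a)\le1/|y-a|$. Define $\rr_s\in[0,1)$ by $s=-\log(1-\rr_s^2)-\rr_s^2/2$, so that $e^s(1-\rr_s)\to\frac12e^{-1/2}$ as $s\to\infty$. The binding field and its signed version are
\[
\Phi_s(\theta):=\sqrt{2\pi}\int_{|y|<R\rr_s}P(y,Re^{i\theta})\,\WW(\dd y),\qquad X_s:=\mp\Phi_s .
\]
We write $X_s(a)$ for $X_s(\theta_a)$. The Fourier expansion of $P$ gives
\begin{equation}\label{E:cov}
\EE\bigl(X_s(0)X_s(\theta)\bigr)=\frac{\rr_s^2}2+\sum_{j\ge1}\frac{\rr_s^{2j+2}}{j+1}\cos j\theta=\int_0^s\gamma_v(\theta)\,\dd v,\qquad\gamma_v(\theta):=\frac{(1-\rr_v^2)^2}{|1-\rr_v^2e^{i\theta}|^2}.
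\end{equation}
So $X$ has independent increments in~$s$, its law does not depend on~$R$, and each $X_\cdot(\theta)$ is a standard Brownian motion. For $|\theta|\le\pi$ we have
\begin{equation}\label{E:gamma}
0\le1-\gamma_s(\theta)\le Ce^{2s}\theta^2,\qquad0\le\gamma_s(\theta)\le Ce^{-2s}\theta^{-2}.
\end{equation}

\subsection{Some Gaussian estimates}
We use three known results. The first is due to Acosta~\cite[Theorem~1.1]{Ac}. Suppose that centered Gaussian fields $Y_s$ on a fixed interval have covariance $-\log(e^{-s}\vee|\theta-\theta'|)+O(1)$, and that $\EE(Y_s(\theta)-Y_s(\theta'))^2\le Ce^s|\theta-\theta'|$ for $|\theta-\theta'|\le e^{-s}$. Then for large $s$ and all $y\ge0$,
\begin{equation}\label{E:Ac}
\PP\bigl(\bigl|\max Y_s-\sqrt2s+\tfrac3{2\sqrt2}\log s\bigr|\ge y\bigr)\le Ce^{-cy}.
\end{equation}
By \eqref{E:gamma}, this applies to $X_s$ on any arc of length at most~$\pi$. It also applies to the linear interpolation of $X_n$ between the anchors.

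The second is due to Duplantier, Rhodes, Sheffield and Vargas~\cite[Proposition~19]{DRSV}. Let $\mathsf k$ be a smooth, compactly supported, positive definite function on $\R$ with $\mathsf k(0)=1$, and let $X'$ be the Gaussian field with covariance $\int_0^{s\wedge s'}\mathsf k(e^v(\theta-\theta'))\dd v$. Then on any bounded interval, $\sqrt2s-\max X'_s\to\infty$ a.s.

The third is the ballot estimate; see \cite{Br} or \cite[Section~4.2]{BL2}. Let $\chi_t(s):=A\log(1+s\wedge(t-s))$, where $A$ is a large fixed constant. For a standard Brownian motion $S$ and $t,y,z\ge0$,
\begin{equation}\label{E:bal0}
\PP\bigl(S_s\le y+\chi_t(s)\ \forall s\le t,\ S_t\ge y-z\bigr)\le C(1+y)(1+z)^2(1+t)^{-3/2}.
\end{equation}
By Girsanov's theorem this yields
\begin{equation}\label{E:bal}
\PP\bigl(S_s\le\kappa s+y+\chi_t(s)\ \forall s\le t,\ S_t\ge\kappa t+y-z\bigr)\le Ce^{\kappa(z-y)-\kappa^2t/2}\,\frac{(1+y)(1+z)^2}{(1+t)^{3/2}}.
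\end{equation}
We also record that, for $0\le s\le t\le n$,
\begin{equation}\label{E:elem}
e^{-\kappa^2t/2}\le e^{-t}n^{3t/(2n)},\qquad n^{t/n}\le1+t,\qquad\chi_n(s)\le\chi_n(t)+\chi_t(s).
\end{equation}

For $y>0$, define the truncated derivative martingale
\[
Z^y_s(\dd\theta):=\bigl(\sqrt2s+y-X_s(\theta)\bigr)\,1_{\{X_v(\theta)\le\sqrt2v+y\ \forall v\le s\}}\,e^{\sqrt2X_s(\theta)-s}\,\dd\theta .
\]

\begin{lemma}\label{L:chaos}
The measures $Z^y_s$ and $(\sqrt2s-X_s)e^{\sqrt2X_s-s}\dd\theta$ converge weakly a.s.\ to finite measures $Z^y$ and $Z$. We have $\EE Z^y\le y\,\dd\theta$ and $\PP(Z^y=Z)\to1$ as $y\to\infty$. For bounded Borel~$f$, $\int f\dd Z_s^y\to\int f\dd Z^y$ in probability. The limits \eqref{E:Z} exist and, if $Z^\pm$ denotes the measure $Z$ for the field $\mp\Phi$, then
\begin{equation}\label{E:zero}
(Z^+,Z^-)\overset{\rm law}=\bigl(e^{-\sqrt2g-1/2}\,\mathsf Z^+,\ e^{\sqrt2g-1/2}\,\mathsf Z^-\bigr),
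\end{equation}
where $g$ is a centered normal with variance $1/2$, independent of $(\mathsf Z^+,\mathsf Z^-)$.
\end{lemma}

\begin{proof}
We have $\mathsf k(x)\le(1-cx^2)_+$. By \eqref{E:gamma}, $\gamma_v(\theta)\ge\mathsf k(Le^v\theta)$ for a large constant~$L$. Slepian's lemma, applied on $\{(s,\theta)\colon s\ge s_0\}$ with $s_0\to\infty$, then shows that $\sqrt2s-\max X_s\to\infty$ a.s.

The measure $Z_s^y$ is a non-negative martingale with mean $y\,\dd\theta$. Hence it converges, and $\EE Z^y\le y\,\dd\theta$ by Fatou's lemma. The indicator in $Z^y_s$ is identically one on an event whose probability tends to one as $y\to\infty$. On that event,
\[
\int e^{\sqrt2X_s-s}\dd\theta\le\frac{Z_s^y(\T)}{\sqrt2s+y-\max X_s}\longrightarrow0,
\]
so $Z$ exists and equals~$Z^y$. Bounded Borel $f$ are handled by approximating them in $L^1(\dd\theta)$ by continuous functions. Finally, by \eqref{E:cov}, $\Phi_s$ is the sum of its average over~$\T$, which converges to a variable $g$ as in the statement, and an independent field distributed as $-h_{\rr_s}$. Substituting this, and using the last display again, gives \eqref{E:Z} and \eqref{E:zero}.
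\end{proof}

\begin{lemma}\label{L:barrier}
Let $\Omega_y:=\{X_s(\theta)\le\kappa s+y+\chi_n(s)\text{ for all }s\le n,\ \theta\in\T\}$. Then $\PP(\Omega_y)\to1$ as $y\to\infty$, uniformly in large~$R$. Moreover, for each $y$,
\begin{equation}\label{E:straight}
\lim_{\Lambda\to\infty}\limsup_{R\to\infty}\ \PP\Bigl(\exists\text{ anchor }a\colon X_n(a)\ge m-y,\ \max_{s\le n}\,(X_s(a)-\kappa s)>\Lambda\Bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By reflection, $\PP(\max_{s\le j}\max X_s\ge x)\le2\PP(\max X_j\ge x)$. By \eqref{E:elem}, $\sqrt2j-\frac3{2\sqrt2}\log j\le\kappa j+C$ for $1\le j\le n+1$. The first claim follows by summing \eqref{E:Ac} over integers~$j$, since $A$ is large.

For \eqref{E:straight} we may increase $y$ and work on~$\Omega_y$. If $X_s(a)-\kappa s>\Lambda$ for some $s\in[j,j+1]$, then $j_*:=j\wedge(n-j)$ exceeds a quantity that diverges with~$\Lambda$. Remove the drift by Girsanov's theorem, which yields a factor of at most $C_yR^{-1}n^{3/2}$. Condition on the increments of the resulting Brownian motion over $[j,j+1]$, and let $w$ be its oscillation there. The path is at least $-w$ at times $j$ and $j+1$. Applying \eqref{E:bal0} on $[0,j]$ and on $[j+1,n]$ bounds the conditional probability by
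\[
C_y(w+\log j_*)^6\,j^{-3/2}(n-j)^{-3/2}.
\]
Averaging over $w$ and summing over $a$ and $j$ leaves the tail of a convergent series.
\end{proof}

The next lemma shows that high points do not see rare events of small depth.

\begin{lemma}\label{L:transfer}
Let $S$ be a standard Brownian motion on $[0,n]$ whose increments over each $[s,t]$ are determined by $\WW$ on $\{R\rr_s\le|y|<R\rr_t\}$. If $\BB$ has depth $\ell\ge2$ and $y,z\ge0$, then
\[
\PP\bigl(\BB,\ S_s\le\kappa s+y+\chi_n(s)\ \forall s\le n,\ S_n\ge m-z\bigr)\le C_yR^{-1}\ell^Ce^{Cz}\,\PP(\BB)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $t:=n-\log\ell-C$ with $C$ large. If $t<n/2$, then $R\le C\ell^2$ and the claim is trivial. Otherwise $(S_s)_{s\le t}$ is independent of the pair formed by $\BB$ and $w:=S_n-S_t$. Given this pair, \eqref{E:bal} and \eqref{E:elem} bound the probability by $C_yR^{-1}\ell^Ce^{C(z+|w|)}1_\BB$. Now use the Cauchy-Schwarz inequality and $\Var w=\log\ell+C$.
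\end{proof}

\begin{lemma}\label{L:two}
Let $S,S'$ be standard Brownian motions with $\dd\langle S,S'\rangle_s=\gamma(s)\dd s$, where $\gamma\colon[0,n]\to[0,1]$ is deterministic. Suppose that $\int_0^j(1-\gamma)+\int_j^n\gamma\le C_0$ for some $j\in[0,n]$. Then the probability that both paths stay below $\kappa s+y$ on $[0,n]$ and end above $m-y$ is at most
\[
C(y,C_0)\,R^{-2}e^j\,\bigl(1+j\wedge(n-j)\bigr)^{-3/2}.
\]
\end{lemma}

\begin{proof}
Write $S=Y^0+Y^1$ and $S'=Y^0+Y^2$ with independent Gaussian martingales, where $Y^0$ has variance rate $\gamma$ and $Y^1,Y^2$ have rate $1-\gamma$. Condition on $Y^1,Y^2$ before time~$j$ and on the increments of $Y^0$ after time~$j$. The supremum $w$ of the absolute values of these three pieces has a Gaussian tail.

What remains is a Brownian path of duration $j+O(1)$ that branches into two independent paths of duration $n-j+O(1)$. In its own time it obeys the stated constraints with $y$ replaced by $y':=y+2w+C$. Suppose it branches at a distance in $[z,z+1]$ below the barrier. Three applications of \eqref{E:bal} bound the probability of this by
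\[
Ce^{Cy'}(1+z)^4e^{-\kappa z}\,e^{-\kappa^2(2n-j)/2}\,(1+j)^{-3/2}(1+n-j)^{-3}.
\]
By \eqref{E:elem}, $e^{-\kappa^2(2n-j)/2}\le R^{-2}e^jn^{3/2}(1+n-j)^{3/2}$. It remains to sum over $z$ and average over~$w$.
\end{proof}

\section{Gibbs-Markov decomposition and convergence}\label{S:4}

\subsection{The decomposition}
Here $B:=B_R$ and $d(z):=R-|z|$. For an anchor~$a$, let $\Sigma(a)$ be the set of sites with argument in $[\theta_a,\theta_a+2/R)$. Put
\[
\tau(z):=\frac{F(z)-\pi R^2}{2\pi R},\qquad T^+(a):=\min_{\Sigma(a)\setminus B}\tau,\qquad T^-(a):=\max_{\Sigma(a)\cap B}\tau,\qquad H(a):=\mp\sqrt{2\pi}\,T^\pm(a).
\]
We will write $H(a)$ as $X_n(a)$ plus a local term, which we now define.

Let $Q:=B(a,\rho)$. For $\zeta\in Q$, let $\KK(\zeta)$ be the set of $f\colon\partial Q\to\R$ for which there is a function $\varphi\ge0$ on $Q\cup\partial Q$ with
\[
\varphi\ge f\text{ on }\partial Q,\qquad\Delta\varphi\le E\text{ on }Q,\qquad\varphi(\zeta)=0 .
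\]
The set $\KK(\zeta)$ is convex, and it contains every function lying below one of its elements. By Lemma~\ref{L:sand}, when $0\notin Q$,
\begin{equation}\label{E:K}
F(\zeta)\ge t\quad\Longleftrightarrow\quad u_t|_{\partial Q}\in\KK(\zeta).
\end{equation}
With $\hat d:=\lceil d\rceil1_B$, consider the boundary data
\begin{equation}\label{E:f}
f_s(z):=\lfloor2d(z)^2\rfloor1_B(z)+4s\,\hat d(z)-\Gamma_\rho(z),\qquad\Gamma_\rho(z):=\sum_{y\in B(a,\rho^2)}G_{B\cap B(a,\rho^3)}(z,y)\,\xi_y ,
\end{equation}
and put $\sigma(\zeta):=\sup\{s\colon f_s\in\KK(\zeta)\}\in[-\infty,\infty]$. Let $Y^+_\rho(a)$ be the minimum of $\sigma$ over the sites of $\Sigma(a)\cap B(a,\rho/2)$ outside~$B$, and let $Y^-_\rho(a)$ be its maximum over those inside~$B$. Let $\Psi_\rho(a)$ be the part of the integral $\Phi_n(a)$ that comes from the cells of the sites in $B(a,\rho)$. The local term is
\[
V_\rho(a):=\mp\bigl(\sqrt{2\pi}\,Y^\pm_\rho(a)-\Psi_{\rho^2}(a)\bigr).
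\]
It is determined by the noise and the auxiliary variables of the tiles that meet $B(a,\rho^2)$.

\begin{proposition}[Gibbs-Markov decomposition]\label{P:GM}
There is $\lambda_0$ such that, for each anchor $a$ and each $\lambda\in[\lambda_0,R^{1/4}]$, one can define an event ``$a$ is $\lambda$-good'' with the following properties.
\begin{enumerate}
\item Its complement is contained in a union $\bigcup_{\ell\ge\lambda}\BB_\ell$, where $\BB_\ell$ has depth $C\ell$ and, for every $p>0$, $\PP(\BB_\ell)\le C_pe^{-p\lambda}\ell^{-p}$.
\item If $a$ is $\lambda$-good, then $|H(a)-X_n(a)|\le14\lambda$. Moreover, for all $\rho\ge\lambda$ and all anchors $a'$ with $|a'-a|\le2\rho$,
\begin{equation}\label{E:osc}
|X_s(a)-X_s(a')|\le\lambda\rho^{-1/8},\qquad0\le s\le n-3\log\rho .
\end{equation}
\item Let $\eps>0$. If $\rho\ge\rho_0(\lambda,\eps)$, $R\ge R_0(\rho)$, and $a$ is both $\lambda$-good and $\lambda^2$-good, then
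\[
|H(a)-X_n(a)-V_\rho(a)|\le\eps .
\]
\end{enumerate}
\end{proposition}

The proof is deferred to Section~\ref{S:5}. We will use the proposition to establish the following statement, in which a superscript indicates the sign.

\begin{proposition}\label{P:main}
There are Borel functions $\bar c_\pm\colon\T\to[0,\infty)$, with $0<\int_I\bar c_\pm\dd Z^\pm<\infty$ a.s.\ for each arc~$I$, such that for all continuous $x_\pm\colon\T\to\R$, in the limit \eqref{E:radii},
\begin{equation}\label{E:main}
\PP\bigl(H^\pm(a)\le m^\pm+x_\pm(\theta_a)\text{ for both signs and all }a\bigr)\longrightarrow\EE\exp\Bigl\{-\sum_\pm\int e^{-\sqrt2x_\pm}\,\bar c_\pm\,\dd Z^\pm\Bigr\}.
\end{equation}
\end{proposition}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:1} from Proposition~\ref{P:main}]
It suffices to treat arcs that partition~$\T$. Let $\widetilde M^\pm(I)$ be defined as $M^\pm(I)$, with $F(z)$ in place of~$N(z)$. By Lemma~\ref{L:chaos}, $Z^\pm$ a.s.\ do not charge the endpoints of the arcs. So we may approximate step functions from above and below by continuous functions in \eqref{E:main}. Put $c_\pm:=e^{-1/2}\bar c_\pm$, and let $M_\infty^\pm(I)$ be the limits claimed in the theorem. Since $\alpha=\sqrt2\cdot\sqrt{2\pi}$, the identity \eqref{E:zero} gives, jointly in both signs and all arcs,
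\begin{equation}\label{E:pois}
\widetilde M^\pm(I)\ \overset{\rm law}\longrightarrow\ M^\pm_\infty(I)\mp g/\sqrt{2\pi},
\end{equation}
with $g$ independent of the variables $M_\infty^\pm(I)$.

It remains to remove the Poisson clock. Let $N_0:=\lfloor\pi R_+^2\rfloor$. By \eqref{E:pois} and the law of large numbers, $N^\pm(I)/N_0\to1$ in probability. Kolmogorov's inequality for $t_N-N$ then shows that
\[
\widetilde M^\pm(I)=M^\pm(I)\mp\frac{t_{N_0}-N_0}{2\pi R_+}+o(1)
\]
in probability. The fraction is independent of $(A_N)$ and converges in law to $g/\sqrt{2\pi}$. A Gaussian characteristic function does not vanish, so we may divide it out of the joint characteristic functions in \eqref{E:pois}. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2} and Corollary~\ref{C:loc}]
The radii $R_\pm:=r\pm(\mm(r)+x_\pm)$ obey \eqref{E:radii}. We have $\delta_N^+<\mm(r)+x_+$ if and only if $N^+(\T)>N$, which reads $M^+(\T)<x_++o(1)$. Similarly, $\delta_N^-\le\mm(r)+x_-$ if and only if $N^-(\T)\le N$, which reads $M^-(\T)\le x_-+o(1)$. Theorem~\ref{T:2} follows because the limiting distribution function is continuous. The corollary follows from Theorem~\ref{T:1} applied to $I$ and its complement, whose limiting maxima are a.s.\ distinct.
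\end{proof}

\subsection{Reduction to blocks}
We turn to Proposition~\ref{P:main}. First we check that the anchors that matter are good.

\begin{lemma}\label{L:typ}
For each $y>0$, with probability tending to one as $R\to\infty$ and then $\lambda\to\infty$, every anchor with $H(a)\vee X_n(a)\ge m-y$ is $\mu$-good for all $\mu\in[\lambda,R^{1/4}]$. Consequently, $\max_{\theta_a\in I}H(a)-m$ is tight for each arc~$I$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:GM}(1), with probability tending to one, all anchors are $\mu$-good for all $\mu\in[\log R,R^{1/4}]$. On this event, suppose that $a$ violates the claim, and let $\mu\ge\lambda$ be the largest parameter for which it is not good. Then $a$ is $2\mu$-good, so $X_n(a)\ge m-y-28\mu$. By Lemma~\ref{L:transfer}, the probability that $\Omega_{y'}$ occurs and such an anchor exists is at most
\[
C_{y,y',p}\sum_{\mu\ge\lambda}\sum_{\ell\ge\mu}\ell^{C-p/2}e^{(C-p/2)\mu}.
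\]
For large~$p$ this tends to zero as $\lambda\to\infty$. Lemma~\ref{L:barrier} now gives the first claim. Tightness follows from it, Proposition~\ref{P:GM}(2) and \eqref{E:Ac}.
\end{proof}

Fix continuous $x=x_\pm$ and integers $\Lambda>\max|x_\pm|$ and $k\ge1$. We will take limits in the order
\begin{equation}\label{E:order}
R\to\infty,\qquad\rho\to\infty,\qquad k\to\infty,\qquad\Lambda\to\infty,
\end{equation}
and call a non-negative quantity \emph{negligible} if its iterated upper limit vanishes.

We realize $\WW$ as the dilation by $R_+$ of one fixed white noise, and let $\GG$ be generated by $\WW$ on $\{|y|<R_+\rr_k\}$. For the minus sign this disc corresponds to a time $k+o(1)$, which we still denote by~$k$. In this realization $X^+$ does not depend on~$R_+$, and $X^-\to-X^+$ uniformly on bounded time intervals.

To gain independence, we cut off the kernel after time~$k$. Let $\psi\colon\R\to[0,1]$ be smooth and even, equal to one on $[-\frac12,\frac12]$ and supported in $[-1,1]$. On the circle $|y|=R\rr_s$ with $s\ge k$, multiply $P(y,Re^{i\theta})$ by $\psi(e^{k/2}(\arg y-\theta))$, and then by the constant that restores its $L^2$-norm on that circle. Call the resulting signed field~$\widehat X$.

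The relative change of the kernel in $L^2$ of that circle is $O(e^{-\frac32(s-k/2)})=O(e^{-3s/4})$. So each $\widehat X_\cdot(\theta)$ is a standard Brownian motion, and the correlation rates of $\widehat X$ are non-negative and within $Ce^{-3s/4}$ of~$\gamma_s$. The increment of $\widehat X-X$ over $[j,j+1]$ has standard deviation $O(e^{-3j/4})$, and its $\theta$-derivative has standard deviation $O(e^j)$. Dudley's entropy bound and L\'evy's maximal inequality give
\begin{equation}\label{E:hat}
\EE\sup_{s,\theta}|\widehat X_s(\theta)-X_s(\theta)|\le C\sum_{j\ge k}\sqrt j\,e^{-3j/4}\underset{k\to\infty}\longrightarrow0 .
\end{equation}

Group the anchors into \emph{blocks} $\beta$ of $\rho$ consecutive anchors, discarding the fewer than $\rho$ that remain. Let $a_\beta$ be the first anchor of~$\beta$, let $\theta_\beta$ be its argument, and put $x_\beta:=x(\theta_\beta)$. With $l:=3\log\rho$ and $n':=n-l$, define for $a\in\beta$
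\[
S_s(a):=\widehat X_{s\wedge n'}(a_\beta)+\widehat X_s(a)-\widehat X_{s\wedge n'}(a),\qquad0\le s\le n .
\]
These are Brownian motions as in Lemma~\ref{L:transfer}, and they agree within a block up to time~$n'$. Let $\cA(a)$ be the event that
\begin{equation}\label{E:A}
S_s(a)\le\kappa s+x_\beta+\Lambda\ \ \forall s\le n,\qquad S_n(a)+\bigl(V_\rho(a)\wedge\Lambda\bigr)>m+x_\beta .
\end{equation}
Put $\cA_\beta:=\bigcup_{a\in\beta}\cA(a)$ and $\cA:=\bigcup_\beta\cA_\beta$.

\begin{lemma}\label{L:red}
Let $\mathcal E_\eps:=\{\exists a\colon H(a)>m+x(\theta_a)+\eps\}$. For each $\eps\in(0,1)$, both $\PP(\mathcal E_\eps\setminus\cA)$ and $\PP(\cA\setminus\mathcal E_{-\eps})$ are negligible.
\end{lemma}

\begin{proof}
Fix~$\lambda$. By Proposition~\ref{P:GM}(2,3) and \eqref{E:hat}, outside an event whose probability vanishes after the first three limits in \eqref{E:order}, every $a\in\beta$ that is $\lambda$-good and $\lambda^2$-good obeys
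\begin{equation}\label{E:close}
\max_{s\le n}|S_s(a)-X_s(a)|\le1,\qquad|H(a)-S_n(a)-V_\rho(a)|+|x(\theta_a)-x_\beta|\le\eps .
\end{equation}

Let $\eta>0$. By Lemma~\ref{L:typ} and \eqref{E:straight}, we can choose $\lambda$ and then $\Lambda_0$ such that, with probability at least $1-\eta$ for large~$R$, each anchor that realizes $\mathcal E_\eps$ has three properties. It is $\lambda$-good and $\lambda^2$-good, it has $X_n(a)\ge m-\Lambda_0$, and it has $X_s(a)\le\kappa s+\Lambda_0$ for all $s\le n$. The probability that a discarded anchor has $X_n(a)\ge m-\Lambda_0$ tends to zero. For any other anchor, \eqref{E:close} implies $\cA(a)$ once $\Lambda$ is large. This proves the first claim.

For the second claim, fix~$\Lambda$. By Lemma~\ref{L:transfer} and Proposition~\ref{P:GM}(1), the probability that $\cA(a)$ occurs for some $a$ that is not both $\lambda$-good and $\lambda^2$-good tends to zero as $\lambda\to\infty$, uniformly in $R$, $\rho$ and~$k$. For the other anchors, $\cA(a)$ and \eqref{E:close} imply~$\mathcal E_{-\eps}$.
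\end{proof}

\subsection{Intensity and Poisson approximation}
Let $p_\beta:=\PP(\cA_\beta\,|\,\GG)$. The next lemma shows that the local terms enter only through a density.

\begin{lemma}\label{L:int}
There are Borel functions $0\le c_{\Lambda,\rho}\le\Lambda e^{\sqrt2\Lambda}$ on~$\T$, non-decreasing in~$\Lambda$ and depending only on $\Lambda$, $\rho$ and the sign, such that
\[
\sum_\beta p_\beta\ \underset{R\to\infty}\longrightarrow\ \int e^{-\sqrt2x(\theta)}\,c_{\Lambda,\rho}(\theta)\,Z_k^{x(\theta)+\Lambda}(\dd\theta)\qquad\text{in probability.}
\]
Here $Z^y_k$ is built from the field $\pm X^+$.
\end{lemma}

\begin{proof}
\emph{Step 1: An exact formula.} Put $W_v(a):=S_{n'+v}(a)-S_{n'}(a)-\kappa v$ for $v\in[0,l]$, and
\[
J_\beta:=\bigcup_{a\in\beta}\Bigl[\,\max_{v\le l}W_v(a)-\Lambda,\ W_l(a)+\bigl(V_\rho(a)\wedge\Lambda\bigr)\Bigr)\subseteq[-\Lambda,\infty).
\]
For large~$\rho$, the set $J_\beta$ is independent of $\WW$ on $\{|y|<R\rr_{n'}\}$, because $R(1-\rr_{n'})\ge c\rho^3$. The event $\cA_\beta$ says that the common path of the block respects the barrier in \eqref{E:A} up to time~$n'$, and that $\kappa n'+x_\beta-S_{n'}\in J_\beta$.

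Let $t:=n'-k$ and $z_0:=\kappa k+x_\beta+\Lambda-X_k(a_\beta)$. If the barrier is violated before time~$k$, then $p_\beta=0$. Otherwise Girsanov's theorem and the reflection principle give
\begin{equation}\label{E:p}
p_\beta=\frac{e^{-\kappa^2t/2}}{\sqrt{2\pi t}}\ \EE\int_{J_\beta}e^{\kappa(z+\Lambda-z_0)}\Bigl(e^{-\frac{(z+\Lambda-z_0)^2}{2t}}-e^{-\frac{(z+\Lambda+z_0)^2}{2t}}\Bigr)\dd z ,
\end{equation}
where the expectation is over $J_\beta$ only. The difference in parentheses is at most $2z_0(z+\Lambda)/t$ and is asymptotic to it. Also $e^{-\kappa^2t/2}t^{-3/2}\sim R^{-1}e^{k+l}$.

\emph{Step 2: The local limit.} Let $\omega_\beta:=(a_\beta\bmod\rho^3\Z^2,\ \theta_\beta)$, a point in a three-dimensional torus. Suppose that $R\to\infty$ and $\omega_\beta\to\omega=(o,\theta)$. After a shift by a vector in $\rho^3\Z^2$, the anchors of $\beta$ converge to the points $o+2jie^{i\theta}$, $0\le j<\rho$, and $d$ converges locally uniformly to the signed distance to the line through them. The shift preserves the dyadic squares of all relevant sizes.

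The variables $Y_\rho^\pm(a)$, $a\in\beta$, depend on the geometry only through finitely many lattice sets and the rounded values in \eqref{E:f}. These data, and the tiles that meet the balls $B(a,\rho^2)$, are specified by finitely many inequalities. (The other circle plays no role, since $R_+-R_-\to\infty$.) For Lebesgue-a.e.~$\omega$, none of these inequalities is an equality in the limit. So $Y^\pm_\rho(a)$ is eventually a fixed function of the shifted noise and auxiliary variables.

The kernels that define $W_v(a)$ and $\Psi_{\rho^2}(a)$ converge in $L^2$ to restrictions of half-plane Poisson kernels, which do not depend on~$k$. Hence $(W(a),V_\rho(a))_{a\in\beta}$ converges in law. Let $J_\omega$ be the set built from the limit. Since $\sup J_\beta\le\Lambda+\max_aW_l(a)$, the integrals in \eqref{E:p}, multiplied by~$t$, are uniformly integrable. Therefore, when the barrier is respected up to time~$k$,
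\begin{equation}\label{E:c}
\frac R{2\rho}\,p_\beta=e^{-\sqrt2x_\beta}\,z_0\,e^{\sqrt2X_k(a_\beta)-k}\bigl(c(\omega)+o(1)\bigr),\qquad c(\omega):=\frac{e^l}{\sqrt{2\pi}\,\rho}\,\EE\int_{J_\omega}(z+\Lambda)e^{\sqrt2z}\,\dd z .
\end{equation}
Also, $Rp_\beta$ is bounded in terms of $k$, $\rho$, $\Lambda$ and $\max|X_k|$.

Both $J_\omega$ and the integrand increase with~$\Lambda$, and so does~$c(\omega)$. To bound it, take a union bound over $a\in\beta$ and remove the drift $-\sqrt2$ of $W(a)$ by Girsanov's theorem. With $W$ now a standard Brownian motion,
\[
c(\omega)\le\frac{e^{\sqrt2\Lambda}}{\sqrt{2\pi}}\,\EE\Bigl(W_l+2\Lambda;\ \max_{v\le l}W_v\le W_l+2\Lambda\Bigr)=\frac{2\Lambda e^{\sqrt2\Lambda}}{\sqrt{2\pi}},
\]
by time reversal and optional stopping.

\emph{Step 3: Averaging over the lattice.} The points $\omega_\beta$ equidistribute in the torus. Indeed, let $v\in\Z^2\setminus\{0\}$. On a closed arc that avoids the two directions orthogonal to~$v$, the phase $v\cdot a_\beta/\rho^3$ has second derivative of exact order $1/R$ in the index of the block. By van der Corput's estimate \cite[Theorem~2.2]{GK}, the corresponding exponential sum over the arc is $O(\sqrt R)$. Weyl's criterion thus applies.

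Almost surely, for a.e.~$\theta$, the maximum over $s\le k$ of $\pm X^+_s(\theta)-\sqrt2s$ differs from $x(\theta)+\Lambda$. So the indicator of the barrier also converges as $\omega_\beta\to\omega$, for a.e.~$\omega$. Each block has angular length $2\rho/R$. The lemma now follows from \eqref{E:c} and the extended continuous mapping theorem, with $c_{\Lambda,\rho}(\theta)$ equal to the average of $c(o,\theta)$ over~$o$.
\end{proof}

\begin{lemma}\label{L:poisson}
With the sum over the blocks of both signs, $\bigl|\PP\bigl((\cA^+\cup\cA^-)^{\rm c}\bigr)-\EE e^{-\sum_\beta p_\beta}\bigr|$ is negligible.
\end{lemma}

\begin{proof}
Constants may depend on $\Lambda$ in this proof. Call two blocks, of either sign, neighbors if their angles differ by at most $3e^{-k/2}$. Given $\GG$, the event $\cA_\beta$ is independent of the family of events attached to the non-neighbors of~$\beta$.

We first separate the signs. Retain only the blocks with $X_{k/4}(a_\beta)\ge1$. Conditioning at time $k/4$ and using \eqref{E:bal} gives
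\[
\PP\bigl(\cA(a),\,S_{k/4}(a)<1\bigr)\le CR^{-1}k\,e^{(1-\kappa^2)k/4},
\]
so the other blocks contribute negligibly to both terms in the lemma. The maximum of $|\partial_\theta X^+_{k/4}|$ has expectation $O(\sqrt k\,e^{k/4})$, and $X^-\to-X^+$. So outside an event in $\GG$ of negligible probability, no two retained blocks of opposite signs are neighbors.

The Chen-Stein bound \cite[Theorem~1]{AGG}, applied given~$\GG$, now shows that the remaining error is at most the sum over the two signs of
\[
b_1:=\sum_{\beta,\beta'\text{ neighbors}}\EE(p_\beta p_{\beta'})\qquad\text{and}\qquad b_2:=\sum_{\beta\ne\beta'\text{ neighbors}}\PP(\cA_\beta\cap\cA_{\beta'}).
\]
The first sum includes $\beta=\beta'$. For an integer $j\in[0,n]$, there are $O(R^2e^{-j})$ pairs of anchors with $1+|a-a'|$ comparable to $Re^{-j}$. For neighbors, $j\ge k/2-C$. By \eqref{E:gamma}, the paths $S(a)$ and $S(a')$ satisfy the hypothesis of Lemma~\ref{L:two} with this~$j$ and an absolute constant~$C_0$. (If $|a-a'|\ge4\rho$, the first anchors of the two blocks are at a comparable distance. Otherwise they are within $C\rho$, which is much less than $Re^{-n'}=\rho^3$.)

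The pairs with $|a-a'|\ge\sqrt\rho$ therefore contribute at most $C(k^{-1/2}+(\log\rho)^{-1/2})$ to~$b_2$. For closer pairs in distinct blocks, $a$ lies within $\sqrt\rho$ of an end of its block, so these contribute at most $C\rho^{-1/2}$.

For~$b_1$, we resample the noise after time $k$ in the second path. Lemma~\ref{L:two} then applies with $j\wedge k$ in place of~$j$, and gives $b_1\le Ck^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
By a diagonal argument, choose a sequence $\rho\to\infty$ along which $c_{\Lambda,\rho}$ converges weak-$*$ in $L^\infty(\T)$, for both signs and each integer~$\Lambda$. The limits $c_\Lambda$ increase a.e.\ to a function $\bar c=\bar c_\pm$ with values in $[0,\infty]$. None of this depends on $x_\pm$ or on the radii.

Take the limits \eqref{E:order} along this sequence in Lemmas~\ref{L:int} and~\ref{L:poisson}. As $\rho\to\infty$ we may replace $c_{\Lambda,\rho}$ by $c_\Lambda$, since $Z_k^{x+\Lambda}$ has a bounded density. This measure lies between $Z_k^y$ and $Z_k^{y'}$ for $y=\Lambda-\max|x|$ and $y'=\Lambda+\max|x|$. So Lemma~\ref{L:chaos} handles $k\to\infty$ and, with monotone convergence, $\Lambda\to\infty$. We find that $\PP((\cA^+\cup\cA^-)^{\rm c})$ tends to the right side of \eqref{E:main}, which we call $\mathcal L(x)$.

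By Lemma~\ref{L:red}, every limit point of the left side of \eqref{E:main} lies between $\mathcal L(x-\eps)$ and $\mathcal L(x+\eps)$. Letting $\eps\downarrow0$ proves \eqref{E:main}.

Finally we use the tightness in Lemma~\ref{L:typ}. Taking $x_\pm$ to be a large constant shows that $\int\bar c\,\dd Z<\infty$ a.s. We may thus redefine $\bar c$ to be zero where it is infinite. Taking $x$ very negative on a subarc of~$I$, and all thresholds large outside~$I$ and for the other sign, shows that $\int_I\bar c\,\dd Z>0$ a.s.
\end{proof}

\section{Proof of the Gibbs-Markov decomposition}\label{S:5}

For a disc $B=B_{R'}$ and $z\in B$, we use the notation
\begin{equation}\label{E:not}
D(z):=\tfrac{\pi R'}2G_B(z,0),\qquad K_z(y):=\frac{G_B(z,y)}{4D(z)},\qquad q:=G_B(\pi R'^2\delta_0-1),
\end{equation}
and $d(z):=R'-|z|$. Near the boundary, $D\approx d$, $q\approx2d^2$, and $K_z$ is close to a Poisson kernel. The precise statements are in the Appendix. The basic identity is
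\begin{equation}\label{E:U}
G_B(t\delta_0-E)(z)=q(z)+4D(z)\Bigl(s-\sum_yK_z(y)\xi_y\Bigr)\qquad\text{for }t=\pi R'^2+2\pi R's .
\end{equation}
We will show that this linear expression is a good approximation of~$u_t$.

\subsection{Screening}
Call a site $z$ \emph{$\ell$-screened} if the following two conditions hold:
\begin{itemize}
\item at most $10\ell^{15/8}$ sites of $B(z,\ell)$ have capacity at most $\ell^{-1/8}$;
\item no self-avoiding path of $\lfloor\ell/5\rfloor$ sites starting at $z$ has all its capacities at most $1/\ell$.
\end{itemize}

\begin{lemma}\label{L:screen}
Let $\ell$ be large. Then $\PP(z\text{ is not $\ell$-screened})\le e^{-c\ell\log\ell}$. Suppose that $z$ is $\ell$-screened, that $0\le u\le\ell^{7/4}$ on $B(z,\ell)\cup\partial B(z,\ell)$, and that $\Delta u=E$ on $B(z,\ell)\cap\{u>0\}$. Then $u(z)=0$.
\end{lemma}

\begin{proof}
The first condition fails with probability at most $e^{-c\ell^{15/8}}$, and the second with probability at most $(4/\ell)^{\lfloor\ell/5\rfloor}$.

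The function $u$ is subharmonic on $B(z,\ell)$. We have $G_{B(z,\ell)}(\Delta u)(z)\le\ell^{7/4}$, and $G_{B(z,\ell)}(z,\cdot)\ge c$ on $B(z,\ell/2)$. So the capacities in $B(z,\ell/2)\cap\{u>0\}$ add up to at most $C\ell^{7/4}$. By the first condition, this set has at most $C\ell^{15/8}$ sites. Whenever $B(x,\ell/100)\subseteq B(z,\ell/2)$, the mean value inequality therefore gives
\[
u(x)\le C\ell^{-2}\sum_{B(x,\ell/100)}u\le C\ell^{-1/8}\max_{B(x,\ell/100)}u .
\]
After $24$ iterations we get $u\le C\ell^{-5/4}\le1/\ell$ on $B(z,\ell/4)$. If $u(z)>0$, the maximum principle provides a path in $\{u>0\}$ from $z$ to $\partial B(z,\ell)$. On its first $\lfloor\ell/5\rfloor$ sites we have $E=\Delta u\le1/\ell$, contrary to the second condition.
\end{proof}

\subsection{Good anchors}
Fix an anchor $a$ and $\lambda\in[\lambda_0,R^{1/4}]$. Put
\[
b_x:=\lambda(1+x/\lambda)^{1/10},\qquad b(z):=b_{|z-a|},\qquad\Theta_\rho:=\sum_{y\notin B(a,\rho)}P(y,a)\,\xi_y .
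\]
We say that $a$ is \emph{$\lambda$-good} if the following conditions hold.
\begin{enumerate}
\item[(G1)] Every $z\in\Z^2$ is $\mu$-screened for all $\mu\ge b(z)$.
\item[(G2)] For each $R'\in\{R-4\lambda,R,R+4\lambda\}$ and $z\in B_{R'}$,
\[
-b(z)^{2/3}\le\sum_yK_z(y)\xi_y-\Theta_\lambda\le b(z)^{2/3}\bigl(1+b(z)/D(z)\bigr).
\]
\item[(G3)] For $B=B_R$, all $\rho\ge\lambda$ and all $z\in B\cap B(a,2\rho)$,
\[
\bigl|G_B\xi(z)-\Gamma_\rho(z)-4D(z)\Theta_{\rho^2}\bigr|\le\lambda\rho^{-1/8}D(z).
\]
\item[(G4)] For all $\rho\ge\lambda$, $\ |\sqrt{2\pi}\,\Theta_\rho-\Phi_n(a)+\Psi_\rho(a)|\le\lambda\rho^{-1/8}$ and $|\Psi_\rho(a)|\le b_\rho^{2/3}$.
\item[(G5)] The bound \eqref{E:osc} holds for all $\rho\ge\lambda$ and all anchors $a'$ with $|a'-a|\le2\rho$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{P:GM}(1)]
We cover the failure of these conditions by events attached to scales $\ell\ge\lambda$. At scale $\ell$ there will be at most $\ell^C$ events, each of depth $C\ell$. For (G1), we attach the pair $(z,\mu)$ to the scale $\ell$ comparable to $|z-a|+\mu$. By Lemma~\ref{L:screen} the event has probability at most $e^{-cb_\ell\log b_\ell}$, which suffices because $b_\ell\ge\lambda\vee\ell^{1/10}$. For the other conditions we show that each event has probability at most $C\exp\{-c\lambda\ell^{1/15}\}$.

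Since $\log\EE e^{v\xi_y}\le v^2$ for all $v\le1/2$, we have the one-sided Bernstein inequality
\begin{equation}\label{E:B1}
\PP\Bigl(\sum_yv_y\xi_y>x\Bigr)\le\exp\Bigl\{-c\min\Bigl(\frac{x^2}{\sum v_y^2},\frac x{\max(v_y)_+}\Bigr)\Bigr\}.
\end{equation}
In particular, if $|v_y|\le C\ell^{-1}(\ell_0/\ell)^{1/4}1_{B(a,2\ell)}(y)$ and $x\le\ell_0\le\ell$, then for each fixed $c'>0$,
\begin{equation}\label{E:B2}
\PP\Bigl(\Bigl|\sum_yv_y\xi_y\Bigr|>c'x(\ell_0/\ell)^{1/8}\Bigr)\le2\exp\bigl\{-cx^2(\ell/\ell_0)^{1/4}\bigr\}.
\end{equation}
We call $B(a,2\ell)\setminus B(a,\ell)$ the shell of scale~$\ell$. The constant $c'$ is chosen so small that the thresholds below add up, over the scales, to the required bounds.

\emph{Condition (G2).} Write $b=b(z)$, and let $\ell_0$ be a power of two comparable to a large multiple of $\lambda+|z-a|$. On shells of scale $\ell\ge\ell_0$, the Poisson kernel of the disc of radius $R'$ with pole $R'a/R$ differs from $P(\cdot,a)$ by $O(\lambda\ell^{-2})$. By Lemma~\ref{L:Martin}, we may apply \eqref{E:B2} to $K_z-P(\cdot,a)$ on each such shell, with $x=b^{2/3}$. Outside the exceptional events, these shells contribute at most $b^{2/3}/2$ in total.

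On $B(a,\ell_0)$, the coefficients $v_y=K_z(y)-P(y,a)1_{\{|y-a|\ge\lambda\}}$ obey, by \eqref{E:A2} and \eqref{E:A3},
\[
\sum v_y^2\le C\log\ell_0,\qquad-1/\lambda\le v_y\le C\log(2+d(z))/D(z).
\]
We apply \eqref{E:B1} to $-v$ with $x=b^{2/3}/2$, and to $v$ with $x=b^{2/3}(1+b/D(z))/2$. Both exponents are at least $c\min(b^{4/3}/\log\ell_0,\lambda b^{2/3})\ge c\lambda\ell_0^{1/15}$.

\emph{Condition (G3).} For $y\in B(a,\rho^2)$, the strong Markov property, \eqref{E:A1} and \eqref{E:A2} give
\[
0\le G_B(z,y)-G_{B\cap B(a,\rho^3)}(z,y)\le CD(z)\rho^{-4}.
\]
On the shells of scale $\ell\ge\rho^2$ we use Lemma~\ref{L:Martin}. After division by $D(z)$, each piece is covered by \eqref{E:B2} with $\ell_0=\rho$, $x=\lambda$ and $\ell\ge\rho^2$. The exponent is at least $c\lambda^2\ell^{1/8}$.

\emph{Condition (G4).} Up to the factor $\sqrt{2\pi}$, the first expression is the sum over shells of scale $\ell\ge\rho$ of
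\[
\sum_yP(y,a)\xi_y-\int P(y,a)1_{\{|y|<R\rr_n\}}\WW(\dd y),
\]
taken over the sites and the cells of the shell. There $P(\cdot,a)$ is $C\ell^{-2}$-Lipschitz, the indicator changes it by $O(\ell^{-2})$, and the tiles have side $O(\sqrt\ell)$. On each tile contained in the shell, replace the kernel by one of its values. There are $O(\ell\log\ell)$ such tiles. They contribute a sum of independent centered variables obeying \eqref{E:KMT}, with coefficients $O(1/\ell)$.

The rest is a linear statistic of $\xi$ plus one of~$\WW$. Their coefficients are $O(\ell^{-3/2})$, except at the $O(\ell^{3/2})$ sites whose tiles leave the shell, where they are $O(1/\ell)$. So their variances are $O(\ell^{-1/2})$. By Bernstein's inequality, the contribution of the shell exceeds $c'\lambda\ell^{-1/8}$ in absolute value with probability at most $C\exp\{-c\lambda\ell^{1/4}\}$. As for $\Psi_\rho(a)$, it is Gaussian with variance $O(\log\rho)$, and $b_\rho^{4/3}/\log\rho\ge c\lambda\rho^{1/15}$.

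\emph{Condition (G5).} Split time into the intervals $[n-\log2\ell,n-\log\ell]$ with $\ell\ge\rho^3$. By \eqref{E:gamma}, the increment of $X(a)-X(a')$ over such an interval has variance $O(\rho^2/\ell^2)$. Its oscillation there exceeds $c'\lambda(\rho/\ell)^{1/2}$ with probability at most $C\exp\{-c\lambda^2\ell^{2/3}\}$.
\end{proof}

From here on the argument is deterministic. If $a$ is $\lambda$-good and $\lambda_0$ is large, (G4) gives
\begin{equation}\label{E:Theta}
|\Theta_\lambda-\Theta_\rho|\le\lambda^{7/8}+b_\rho^{2/3}\ \ (\rho\ge\lambda),\qquad|\sqrt{2\pi}\,\Theta_\lambda-\Phi_n(a)|\le\lambda,\qquad|\Theta_\lambda|\le\sqrt R .
\end{equation}
The last bound follows from the first, because $\Theta_\rho=0$ for $\rho>2R$.

\subsection{Flatness of the front}

\begin{proposition}\label{P:flat}
Let $a$ be $\lambda$-good, $R'\in\{R-4\lambda,R,R+4\lambda\}$ and $|s-\Theta_\lambda|\le\lambda^{2/3}$. Put $t:=\pi R'^2+2\pi R's$, $B:=B_{R'}$ and $U:=G_B(t\delta_0-E)$. Then $F(z)<t$ when $d(z)\ge b(z)$, and $F(z)>t$ when $d(z)\le-3b(z)$. Moreover,
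\begin{equation}\label{E:flat}
0\le u_t-U\le Cb^{5/3}\qquad\text{on }\Z^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{E:U} and (G2),
\begin{equation}\label{E:Ub}
q-8Db^{2/3}-4b^{5/3}\le U\le q+8Db^{2/3}\qquad\text{on }B .
\end{equation}
By \eqref{E:A3} and \eqref{E:A4}, it follows that $U>0$ where $d\ge b$, and that
\begin{equation}\label{E:Uc}
U\ge-Cb^{5/3}\ \text{ on }\Z^2,\qquad\Delta U\le Cb^{2/3}1_{\partial B}\ \text{ on }\Z^2\setminus B .
\end{equation}
Since $u_t\ge U$ by Lemma~\ref{L:sand}, the first claim follows.

Let $t^*$ be the first time at which a site with $d(z)\le-3b(z)$ is occupied. Put $t':=t\wedge t^*$ and $v:=u_{t'}-U$. By \eqref{E:obst} and \eqref{E:Uc},
\begin{equation}\label{E:v}
v\le Cb^{5/3}\ \text{ on }\{u_{t'}=0\},\qquad\Delta v\ge-Cb^{2/3}1_{\partial B}\ \text{ on }\{u_{t'}>0\}.
\end{equation}
We claim that $v\le Cb^{5/3}$ everywhere. Let $\bar v(\ell)$ be the maximum of $v_+$ on $B(a,\ell)$. Fix a large constant~$L$ and let $\ell\ge\lambda$. Run a walk from $z\in B(a,\ell)$ until it hits $\{u_{t'}=0\}$ or leaves $B(a,L\ell-1)$. Before that time it stays in the disc $B'$ of radius $R'+3b_{L\ell}$.

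The starting point is within $CL^{1/10}\ell$ of the complement of~$B'$. By \eqref{E:A1}, the walk leaves $B(a,L\ell-1)$ first with probability at most $CL^{-9/10}$. By \eqref{E:A5}, its expected number of visits to $\partial B$ is at most $Cb_{L\ell}$. Optional stopping and \eqref{E:v} thus give
\[
\bar v(\ell)\le Cb_{L\ell}^{5/3}+CL^{-9/10}\,\bar v(L\ell),
\]
with $C$ independent of~$L$. The supremum $v^*$ of $\bar v(\ell)/b_\ell^{5/3}$ over $\ell\ge\lambda$ is finite, since $v$ has finite support. As $b_{L\ell}^{5/3}\le L^{1/6}b_\ell^{5/3}$, we get $v^*\le CL^{1/6}+CL^{1/6-9/10}v^*$. For large $L$ this proves the claim.

Suppose that $t^*\le t$, and let $z$ be the site occupied at time~$t^*$. Choose $\mu\in[b(z),2b(z))$. The ball $B(z,\mu)$ and its boundary lie outside~$B$, and there $u_{t^*}=v\le C\mu^{5/3}<\mu^{7/4}$. The last bound persists slightly after time~$t^*$, when $u(z)$ is positive. This contradicts (G1) and Lemma~\ref{L:screen}. Hence $t^*>t$ and $t'=t$, which proves the remaining claims.
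\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:GM}(2)]
A site $z\in\Sigma(a)$ with $x:=\bigl||z|-R\bigr|$ has $|z-a|\le x+2$, and hence $b(z)\le\lambda+(x+2)/10$. Apply Proposition~\ref{P:flat} with $s=\Theta_\lambda$ and $R'=R+4\lambda$, and use $|\Theta_\lambda|\le\sqrt R$. This gives $\tau(z)\le\Theta_\lambda+5\lambda$ for all $z\in\Sigma(a)$ with $|z|\le R+2$. With $R'=R-4\lambda$ we get $\tau(z)\ge\Theta_\lambda-5\lambda$ for all $z\in\Sigma(a)$ with $|z|\ge R-2$. The sector has width about $2$ near~$a$, so it contains sites with $x\le2$ on both sides of the circle. Therefore
\begin{equation}\label{E:rough}
|T^\pm(a)-\Theta_\lambda|\le5\lambda .
\end{equation}
Together with \eqref{E:Theta} this gives $|H(a)-X_n(a)|\le14\lambda$. The bound \eqref{E:osc} is (G5).
\end{proof}

\subsection{Localization}
It remains to improve the error from $O(\lambda)$ to $o(1)$. By \eqref{E:flat}, we know $u_t$ on $\partial Q$ up to a small power of~$\rho$. Convexity will show that an error of this size amounts to a vanishing shift in time.

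\begin{proof}[Proof of Proposition~\ref{P:GM}(3)]
Let $B=B_R$ and $\eps\in(0,1)$. Constants $C_\lambda$ depend only on~$\lambda$. Consider the times $t=\pi R^2+2\pi Rs$ in the window $|s-\Theta_\lambda|\le6\lambda$. By \eqref{E:Theta}, $|s-\Theta_{\lambda^2}|\le7\lambda\le\lambda^{4/3}$. So Proposition~\ref{P:flat} applies with $\lambda^2$ in place of $\lambda$ and $R'=R$.

For large $\rho$, the sites of $\Sigma(a)\setminus B(a,\rho/2)$ are therefore occupied throughout the window if they lie in~$B$, and vacant if they do not. In view of \eqref{E:rough}, the extremum defining $T^\pm(a)$ is attained in $B(a,\rho/2)$.

Put $\tilde s:=s-\Theta_{\rho^2}$, so that $|\tilde s|\le C_\lambda\rho^{1/6}$ by \eqref{E:Theta}. For large~$R$ we have $q=2d^2+O(1)$ and $D=\hat d+O(1)$ on $B\cap\partial Q$. Hence \eqref{E:U}, (G3) and \eqref{E:flat} give
\[
|u_t-f_{\tilde s}|\le C_\lambda(\rho^{-1/8}\hat d+\rho^{1/6})\qquad\text{on }\partial Q .
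\]
For large $\rho$, and with $\eta:=C_\lambda\rho^{1/6}$, it follows that
\begin{equation}\label{E:sand}
f_{\tilde s-\eps/2}-\eta\le u_t\le f_{\tilde s+\eps/2}+\eta\qquad\text{on }\partial Q .
\end{equation}
By \eqref{E:Ub}, both $u_t$ and $f_{\tilde s+\eps}$ are at most $C_\lambda(\rho\hat d+\rho^{1/6})$ on~$\partial Q$.

Let $\zeta\in B(a,\rho/2)$. The constant function $M:=(\rho/4)^{7/4}$ belongs to $\KK(\zeta)$. To see this, let $\varphi$ be the pointwise infimum of the non-negative functions with $\Delta\varphi\le E$ on $Q$ and $\varphi\ge M$ on~$\partial Q$. It has these properties itself, it is at most~$M$, and by minimality $\Delta\varphi=E$ on $Q\cap\{\varphi>0\}$. By (G1), $\zeta$ is $(\rho/4)$-screened, so $\varphi(\zeta)=0$ by Lemma~\ref{L:screen}.

Now let $f\in\KK(\zeta)$ obey $f\le C_\lambda(\rho\hat d+\rho^{1/6})$, and put $\vartheta:=2\eta/M$. Then $\vartheta\rho\le C_\lambda\rho^{-7/12}$, and so for large $\rho$,
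\[
(1-\vartheta)f+\vartheta M\ge f+\eta-2\eps\hat d .
\]
By convexity, $f+\eta-2\eps\hat d\in\KK(\zeta)$. We apply this to $f=u_t$ and to $f=f_{\tilde s+\eps}$, and note that $f_{s'}-2\eps\hat d=f_{s'-\eps/2}$. With \eqref{E:sand} we obtain
\[
f_{\tilde s+\eps}\in\KK(\zeta)\quad\Longrightarrow\quad u_t|_{\partial Q}\in\KK(\zeta)\quad\Longrightarrow\quad f_{\tilde s-\eps}\in\KK(\zeta).
\]
By \eqref{E:K}, for every $s$ in the window, $\tau(\zeta)\ge s$ implies $\sigma(\zeta)\ge\tilde s-\eps$, and $\tau(\zeta)<s$ implies $\sigma(\zeta)\le\tilde s+\eps$. Taking $s=T^\pm(a)$ in the first implication and $s\downarrow T^\pm(a)$ in the second gives
\[
|T^\pm(a)-\Theta_{\rho^2}-Y_\rho^\pm(a)|\le\eps .
\]
Finally, (G4) at scale $\rho^2$ turns this into $|H(a)-X_n(a)-V_\rho(a)|\le\sqrt{2\pi}\,\eps+\lambda\rho^{-1/4}$. Since $\eps$ was arbitrary, the proof is complete.
\end{proof}

\appendix
\section{The Green function of a lattice disc}

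Let $B=B_R$ with $R$ large, and use the notation \eqref{E:not}. The standard facts quoted here can be found in Chapters 4--6 of~\cite{LL}. The potential kernel obeys $\fa(x)=\frac2\pi\log|x|+c_0+O(|x|^{-2})$. Writing $x_B$ for the exit point of the walk from~$B$, we have $G_B(z,y)=\EE_z\fa(x_B-y)-\fa(z-y)$.

The disc lies in a half-plane whose boundary is at distance $d(z)$ from $z\in B$. So the gambler's ruin estimate gives
\begin{equation}\label{E:A1}
\PP_z\bigl(\text{the walk reaches distance $\ell$ from $z$ before leaving }B\bigr)\le C(1+d(z))/\ell .
\end{equation}
Decompose the walk at its exits from balls around $z$ whose radii grow geometrically and stay away from $|z-y|$. Each piece visits $y$ a bounded number of times on average, so
\begin{equation}\label{E:A2}
G_B(z,y)\le C\min\Bigl\{\frac{1+d(z)}{1+|z-y|},\ \log(2+d(z))\Bigr\}.
\end{equation}
The expansion of~$\fa$, together with a bounded number of inward steps for sites near the boundary, yields
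\begin{equation}\label{E:A3}
D\ge c(1+d)\ \text{ on }B,\qquad D(z)=R\log(R/|z|)+O(1)\ \text{ for }|z|\ge\sqrt R .
\end{equation}

Next, $q(z)=\phi(z)-\EE_z\phi(x_B)$ for $\phi(z):=|z|^2-R^2-\pi R^2(\fa(z)-c_0-\frac2\pi\log R)$, and $\phi=O(1)$ on~$\partial B$. For $|z|\ge R/2$ this gives $q=|z|^2-R^2+2R^2\log(R/|z|)+O(1)$. For $|z|<R/2$ we have $q=2RD-(R^2-|z|^2)+O(R)\ge cRD$. Hence
\begin{equation}\label{E:A4}
q\ge cDd-C\ \text{ on }B,\qquad q=2d^2+O(1+d^3/R)\ \text{ for }|z|\ge R/2 .
\end{equation}

Let $B':=B_{R+b}$ with $b\ge1$. By \eqref{E:A3}, $\omega_B\ge c/R$ on~$\partial B$. The strong Markov property and \eqref{E:A2} give
\[
\sum_xG_{B'}(z,x)\,\omega_B(x)=G_{B'}(z,0)-G_B(z,0)\le\max_{x\notin B}G_{B'}(x,0)\le Cb/R,
\]
and so, for every $z$,
\begin{equation}\label{E:A5}
\sum_{x\in\partial B}G_{B'}(z,x)\le Cb .
\end{equation}

\begin{lemma}\label{L:Martin}
Let $|a|=R$ and $z,y\in B$. Suppose that $\ell:=|y-a|$ is at least a large constant times $1+|z-a|$. Then
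\[
|K_z(y)-P(y,a)|\le\frac C\ell\Bigl(\frac{1+|z-a|}\ell\Bigr)^{1/4}.
\]
\end{lemma}

\begin{proof}
We first show that, for $w\in B$ with $|w-a|\le\ell/4$,
\begin{equation}\label{E:A6}
G_B(w,y)=\frac1\pi\log\Bigl(1+\frac{(R^2-|w|^2)(R^2-|y|^2)}{R^2|w-y|^2}\Bigr)+O(\ell^{-1/2}).
\end{equation}
If $d(y)\le\sqrt\ell$, then the logarithm is $O(\ell^{-1/2})$, and so is $G_B(w,y)$ by \eqref{E:A2}. If $y=0$, we use \eqref{E:A3}. Otherwise let $\hat y\notin B$ be a site nearest to $R^2y/|y|^2$. For $x\in\partial B$,
\[
\fa(x-y)=\fa(x-\hat y)+\tfrac2\pi\log(|y|/R)+O(1/d(y)).
\]
Since $\fa(\cdot-\hat y)$ is harmonic on~$B$, we get
\[
G_B(w,y)=\fa(w-\hat y)-\fa(w-y)+\tfrac2\pi\log(|y|/R)+O(\ell^{-1/2}),
\]
and this is \eqref{E:A6}.

Put $s:=\ell^{3/4}(1+|z-a|)^{1/4}$, so that $2(1+|z-a|)\le s\le\ell/8$. The function $f(w):=G_B(w,y)-4D(w)P(y,a)$, extended by zero outside~$B$, is harmonic on $B\cap B(a,s)$. Expanding \eqref{E:A6} and \eqref{E:A3} shows that $|f|\le C(\ell^{-1/2}+s^2/\ell^2)\le Cs^2/\ell^2$ on $\partial B(a,s)$. By optional stopping and \eqref{E:A1}, $|f(z)|\le C(1+d(z))s/\ell^2$. Dividing by $4D(z)$ proves the lemma.
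\end{proof}

\end{document}
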